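\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage{fullpage}

\DeclareMathOperator{\Vol}{V}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\T}{\mathbb T}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bP}{\mathbf P}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Flexibility of $Q$-curvature]{Flexibility of $Q$-curvature in dimension three and the volume comparison conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

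\keywords{$Q$-curvature, volume comparison, prescribed curvature, hyperbolic knots.}

\begin{abstract}
We prove that on a closed three-manifold, every smooth function and every positive number occur together as the $Q$-curvature and the volume of a Riemannian metric. In particular, every closed three-manifold carries a metric of positive constant $Q$-curvature. More generally, in every dimension other than four, metrics with prescribed $Q$-curvature and negative scalar curvature approximate any given metric in the $L^p$ and Gromov--Hausdorff senses, with the same volume. This settles the volume comparison conjecture of Lin and Yuan: it holds in dimension four, as they showed, and it fails on every closed hyperbolic manifold of any other dimension. The main step is a compactly supported deformation of $\R^3$ with nonnegative $Q$-curvature, obtained by replacing a thin tube with the exterior of a hyperbolic knot.
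\end{abstract}

\maketitle

\section{Introduction}

Let $(M^n,g)$ be a Riemannian manifold with $n\geq3$. Write $S_g$ for its Schouten tensor and $\sigma_g=tr_gS_g=\frac{R_g}{2(n-1)}$ for the normalized scalar curvature. Branson's $Q$-curvature (\cite{Bra85}) is
\begin{equation}\label{eq:Q}
Q_g=-\Delta_g\sigma_g-2|S_g|_g^2+\frac n2\sigma_g^2 .
\end{equation}
Inside a conformal class it is governed by the Paneitz operator (\cite{Pan08}), and there is a rich existence theory when the scalar curvature is positive (see \cite{GM15,HY16}).

Lin and Yuan asked what $Q$-curvature says about a metric when the conformal class is allowed to vary. Their answers resemble the classical theorems on scalar curvature. A metric with $Q_g\geq0$ close to a closed flat metric is flat, and on $T^4$ no closeness is needed (\cite{LY16}). If $\bar g$ is a strictly stable positive Einstein metric, then $Q_g\geq Q_{\bar g}$ implies $\Vol_M(g)\leq\Vol_M(\bar g)$ for all $g$ that are $C^4$-close to $\bar g$ (\cite{LY21}). Using the Gauss--Bonnet--Chern formula, they proved this comparison for all metrics on $\Sph^4$ and on closed hyperbolic four-manifolds. This led them to the following fourth order version of Schoen's conjecture.

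\begin{conjecture}[Lin--Yuan {\cite[Section 6]{LY21}}]\label{conj}
On a closed hyperbolic manifold $(M^n,\bar g)$ of dimension $n\geq3$, every metric $g$ with $Q_g\geq Q_{\bar g}$ satisfies $\Vol_M(g)\leq\Vol_M(\bar g)$.
\end{conjecture}

Behind the conjecture is a more basic question: does a lower bound on $Q$-curvature restrict the topology or the size of a closed manifold at all? To our knowledge it was not even known whether $T^3$ has a metric with $Q_g>0$. Our main result answers the question in dimension three.

\begin{theorem}\label{thm:three}
Let $M$ be a closed three-manifold. For every $f\in C^\infty(M)$ and every $\upsilon>0$, there is a smooth metric $g$ on $M$ with
$$Q_g=f,\qquad \Vol_M(g)=\upsilon,\qquad R_g<0 .$$
In particular, $M$ carries metrics with $Q_g\equiv1$ and arbitrarily large volume.
\end{theorem}

We obtain it from an approximation theorem, which shows that away from dimension four the $Q$-curvature does not restrict even the distance function of a metric, up to an arbitrarily small error.

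\begin{theorem}\label{thm:approx}
Let $(M^n,\bar g)$ be a closed Riemannian manifold with $n\geq3$ and $n\neq4$, and let $f\in C^\infty(M)$. There is a sequence of smooth metrics $g_i$ on $M$ such that
\begin{enumerate}
\item $Q_{g_i}=f$, $\ \Vol_M(g_i)=\Vol_M(\bar g)$ and $\max_MR_{g_i}\to-\infty$;
\item $C^{-1}\bar g\leq g_i\leq C\bar g$, where $C$ depends only on $n$;
\item $g_i\to\bar g$ in $L^p$ for every $p<\infty$, and $\dist_{g_i}\to\dist_{\bar g}$ uniformly on $M\times M$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:conj}
Conjecture \ref{conj} is true if and only if $n=4$. On every closed hyperbolic manifold $(M^n,\bar g)$ with $n\geq3$ and $n\neq4$, each positive number is the volume of a metric $g$ with $Q_g=Q_{\bar g}$ and $R_g<0$.
\end{corollary}

\begin{remark}
The counterexamples have negative scalar curvature, so the conjecture cannot be repaired by asking $R_g$ to have the sign of $R_{\bar g}$. Theorem \ref{thm:approx} also shows that, for $n\neq4$, there is no manifold on which the closeness assumption in the volume comparison theorem of \cite{LY21} can be dropped. The same is true of the rigidity theorems for flat and Ricci-flat metrics in \cite{LY16,LY21}.
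\end{remark}

Earlier results on prescribing $Q$-curvature outside a conformal class follow the method of Kazdan and Warner (\cite{KW75}) and start from a suitable background metric. Lin and Yuan \cite{LY16} realized every function on a manifold that has a $Q$-flat metric which is not $Q$-singular. Cruz and Cruz \cite{CC19} realized functions subject to a sign condition, given a metric of constant $Q$-curvature. Case, Lin and Yuan \cite{CLY19} prescribed $Q$-curvature and volume together, in a neighborhood of their values at a metric that is not $Q$-critical. Theorem \ref{thm:approx} is a global form of this last result, with no hypothesis on the manifold. On the side of rigidity, Jiang, Li and Wang \cite{JLW26} recently proved Bray's conjecture and deduced the spherical volume comparison for $Q$-curvature under the extra assumption $Ric_g\geq\eps_n(n-1)g$, for some $\eps_n<1$. See also \cite{LW23} for dimension four.

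The source of all the flexibility is a single metric on $\R^n$.

\begin{theorem}\label{thm:island}
For $n\geq3$ and $n\neq4$, there is a smooth metric on $\R^n$ which is Euclidean outside the open unit ball, and has positive $Q$-curvature and negative scalar curvature at every point of that ball.
\end{theorem}

By the local rigidity theorem of \cite{LY16}, this metric cannot be a small perturbation of the Euclidean one. For $n\geq5$ it comes from a large conformal change, and the proof is short. Dimension three is the real difficulty. There the conformal changes we use have the form $(1-\frac w2)^{-4}g$ with $w\geq0$, and they degenerate before $w$ becomes large.

Our construction in dimension three is based on the identity
$$Q_g=\Delta_g(-\sigma_g)+\frac56\sigma_g^2-2|\mathring S_g|^2_g .$$
The first term allows one to move negative $Q$-curvature from place to place, and the second allows a hyperbolic region to absorb it. We first move all the negative $Q$-curvature to finitely many points and pass a closed curve through them. We then remove a thin tube around the curve and glue in the exterior of a hyperbolic knot, by means of an explicit collar. In general this changes the topology. To prevent that, we begin by adding a summand $\Sph^1\times\Sph^2$ and let the curve cross its essential sphere exactly once. The knot exterior then cancels the summand.

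Several ideas come from the theory of negative curvature. Hyperbolic link complements were used to construct negative Ricci curvature on three-manifolds by Gao and Yau \cite{GY86} and by Brooks \cite{Bro89}. The scheme of building one deformation of Euclidean space and distributing small copies of it over a manifold is due to Lohkamp \cite{Loh94,Loh95}. Our last step, which lowers the $Q$-curvature to a prescribed function, is an analogue of his theorem in \cite{Loh99}. It uses oscillations in the manner of Nash \cite{Nas54}, together with the idea from \cite{KW75} of inverting the curvature map in a weak norm.

Section \ref{sec:pre} fixes notation. In Section \ref{sec:collar} we build the collar, and in Section \ref{sec:island} we prove Theorem \ref{thm:island}. Section \ref{sec:increase} makes the $Q$-curvature large on an arbitrary closed manifold. Section \ref{sec:prescribe} lowers it to the prescribed function and completes the proofs. Section \ref{sec:remarks} discusses the limits of the results.

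\section{Preliminaries and notation}\label{sec:pre}

\subsection{Notation}
Closed manifolds are connected and need not be orientable. We assume $n\geq3$ and $n\neq4$, and put
$$m=\frac{n-4}2,\qquad q=\frac{n+4}{n-4}.$$
We write $g_E$ for the Euclidean metric, $B_r$ for the open Euclidean ball of radius $r$ about the origin, and $\Delta_g=g^{ij}\nabla_i\nabla_j$. For a function or tensor $h$ in given coordinates, $|h|_k$ is the pointwise sum of the absolute values of the derivatives of its components of orders $0,\dots,k$. We use the Paneitz operator and a second order companion:
$$P_gw=\Delta_g^2w+div_g\big[(4S_g-(n-2)\sigma_gg)\,dw\big]+mQ_gw,\qquad D_gw=\Delta_gw-m\sigma_gw .$$
To treat the two curvatures at once, we set
$$\bQ_g=(Q_g,-\sigma_g),\qquad \bP_gw=(P_gw,D_gw).$$
Inequalities involving such pairs are meant for both components.

\begin{definition}
A metric $g$ is \emph{admissible} on a set if $\bQ_g>0$ there, that is, if $Q_g>0$ and $R_g<0$.
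\end{definition}

Admissibility is invariant under scaling and is an open condition on the $4$-jet of $g$. Hyperbolic metrics are admissible.

\subsection{Basic conformal formulae}
If $u=1+mw>0$, we put $g[w]=u^{2/m}g$. For $n=3$ this is $(1-\frac w2)^{-4}g$. The usual transformation laws become
\begin{equation}\label{eq:conf}
Q_{g[w]}=u^{-q}\,(Q_g+P_gw),\qquad
-\sigma_{g[w]}=u^{-1-\frac2m}\left(-\sigma_g+D_gw+u^{-1}|dw|_g^2\right).
\end{equation}
Thus $g[w]$ is admissible wherever $\bQ_g+\bP_gw>0$. Moreover, if $|w|$ is smaller than a dimensional constant, then
\begin{equation}\label{eq:half}
\bQ_{g[w]}\geq\tfrac12(\bQ_g+\bP_gw)\qquad\text{wherever }\ \bQ_g+\bP_gw\geq0 .
\end{equation}

For $\Lambda>0$, let $\chi_\Lambda(x)=\exp\big(-\Lambda/(1-|x|^2)\big)$ on $B_1$, extended by zero.

\begin{lemma}\label{lem:bump}
Let $0<a<1$ and $k\in\{1,2\}$. Consider a family of differential operators $\mathcal L$ on $B_1$ with uniformly bounded coefficients and principal part $(g^{ij}\partial_i\partial_j)^k$, where $g$ is uniformly positive definite. If $\Lambda$ is large, then $\mathcal L\chi_\Lambda\geq\chi_\Lambda$ on $\{a\leq|x|<1\}$ for every $\mathcal L$ in the family.
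\end{lemma}

\begin{proof}
Let $\varphi=\Lambda/(1-|x|^2)$. For $a\leq|x|<1$ we have $|d\varphi|\geq2a\Lambda(1-|x|^2)^{-2}$, and so $|\partial^j\varphi|\leq C\Lambda^{-1}|d\varphi|^j$ for $2\leq j\leq4$ and $\Lambda\geq1$. Hence $\mathcal Le^{-\varphi}=|d\varphi|_g^{2k}\big(1+O(\Lambda^{-1})\big)e^{-\varphi}$.
\end{proof}

The lemma applies to $P_g$ and $D_g$ for uniformly positive definite metrics that are bounded in $C^4$.

\section{A collar from a flat tube to a hyperbolic cusp}\label{sec:collar}

In this section $n=3$. We use coordinates $(t,\theta,y)$, and \emph{invariant} means invariant under translations in $(\theta,y)$. Let
$$g_F=e^{-2t}(dt^2+d\theta^2)+dy^2 .$$
This is the flat metric in cylindrical coordinates, with $e^{-t}$ the distance to the axis.

\begin{proposition}\label{prop:collar}
There are $T>2$ and an invariant metric $\hat g$ on $(-\infty,T]\times\R^2$ with the following properties.
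\begin{enumerate}
\item $\hat g=g_F$ for $t\leq0$, and $\hat g$ is admissible for $t>0$.
\item For $0<t\leq1$, the tensor $h=\hat g-g_F$ satisfies $|h|_4\leq CQ_{\hat g}$ and $|h|_2\leq-C\sigma_{\hat g}$.
\item Near $t=T$ we have $\hat g=b^2(\lambda-t)^{-2}(dt^2+d\theta^2+\kappa^2dy^2)$, for constants $b,\kappa>0$ and $\lambda>T+2\pi$.
\end{enumerate}
\end{proposition}

\subsection{Construction of the collar}
We first let the cone angle around the axis decrease to zero.

\begin{lemma}\label{lem:cone}
There are $\beta>1$, $c>0$ and a metric $g_\psi=e^{2\psi(t)}(dt^2+d\theta^2)+dy^2$ on $\R^3$ which satisfies (1) and (2), with $e^{2\psi}=c^2t^{-2\beta}$ for $t\geq2\beta$. Moreover,
$$g_\beta=t^{-2\beta}(dt^2+d\theta^2)+dy^2$$
is admissible for all $t>0$.
\end{lemma}

\begin{proof}
For the product of a line and a surface of Gaussian curvature $K$, the Schouten tensor has eigenvalues $\frac K2,\frac K2,-\frac K2$. Hence
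\begin{equation}\label{eq:product}
\sigma=\frac K2,\qquad Q=-\frac12\Delta K-\frac98K^2 .
\end{equation}
Fix $s_0\in(0,1)$ such that $e^{-1/s_0}<\frac12$ and the first four derivatives of $e^{-1/s}$ are positive on $(0,s_0]$. Choose a smooth function $\Theta$ with
$$\Theta=1\ \text{ for } s\leq0,\qquad \Theta=1-e^{-1/s}\ \text{ for }0<s\leq s_0,\qquad \Theta=1/s\ \text{ for }s\geq2,$$
and with $\nu:=-\Theta'>0$ for $s>0$. For $0<\delta\leq s_0$ put $\psi(t)=-\int_0^t\Theta(\delta\tau)\,d\tau$. Then $K=-e^{-2\psi}\psi''=-\delta e^{-2\psi}\nu$, where $\Theta$ and $\nu$ are evaluated at $s=\delta t$. By \eqref{eq:product},
\begin{equation}\label{eq:bracket}
Q_{g_\psi}=\frac\delta2e^{-4\psi}\left[\delta^2\nu''+4\delta\Theta\nu'+\Big(4\Theta^2-\frac{17}4\delta\nu\Big)\nu\right].
\end{equation}
Let $\delta$ be small. On $(0,s_0]$ the bracket is at least $\delta^2\nu''>0$. On $[s_0,2]$ it is uniformly close to $4\Theta^2\nu>0$. Where $\Theta=1/s$, it equals $s^{-4}(4-\frac{49}4\delta+6\delta^2)>0$. Fix such a $\delta$ and put $\beta=1/\delta$. This proves (1) and the formula for $e^{2\psi}$. The same computation with $\Theta=1/s$ for all $s>0$ shows that $g_\beta$ is admissible.

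For (2), let $\eta=\psi+t$, so that $h=e^{-2t}(e^{2\eta}-1)(dt^2+d\theta^2)$. The function $\eta$ vanishes for $t\leq0$, and its first five derivatives are positive on $(0,1]$. Hence $0<\eta\leq\eta'\leq\eta''\leq\eta'''\leq\eta''''$ there, which gives $|h|_2\leq C\eta''$ and $|h|_4\leq C\eta''''$. On the other hand, $-\sigma_{g_\psi}=\frac12e^{-2\psi}\eta''$, and $Q_{g_\psi}\geq\frac12e^{-4\psi}\eta''''$ by \eqref{eq:bracket}.
\end{proof}

Next we open $g_\beta$ into a hyperbolic end. Let $g_H=(1-t)^{-2}(dt^2+d\theta^2+dy^2)$.

\begin{lemma}\label{lem:open}
There is an invariant admissible metric $g_*$ on $(0,1)\times\R^2$ which equals $g_\beta$ for $t\leq\frac12$ and equals a constant multiple of $g_H$ for $t$ near $1$.
\end{lemma}

\begin{proof}
Let $\omega$ be the smooth function on $(-\infty,1)$ with $\omega=0$ for $s\leq0$ and
$$\omega''''(s)=e^{-1/s}(1-s)^{-7/2}\qquad\text{for }0<s<1 .$$
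Since $\omega''''$ is increasing, $0<\omega\leq\omega'\leq\dots\leq\omega''''$ on $(0,1)$. By integration, $\omega$ has a finite limit $\omega(1)$. Moreover, $\omega(1)-\omega(s)$ and its first four derivatives are asymptotic, as $s\to1$, to $\frac{16}{15e}(1-s)^{1/2}$ and its corresponding derivatives.

Put $z=1-t$ and $w=2\omega(1-z/\eps)/\omega(1)$, where $0<\eps<\frac12$. Then $w=0$ for $t\leq1-\eps$. For $1-\eps<t<1$ we have $w<2$ and $0<w^{(j)}\leq\eps w^{(j+1)}$ for $0\leq j\leq3$, the derivatives being taken in $t$. On functions of $t\in[\frac12,1]$, the operators $P_{g_\beta}$ and $D_{g_\beta}$ have bounded coefficients and leading terms $t^{4\beta}\partial_t^4$ and $t^{2\beta}\partial_t^2$. So for small $\eps$ we have $\bP_{g_\beta}w\geq0$, and $g_\beta[w]$ is admissible on $(0,1)\times\R^2$.

As $z\to0$, the function $1-\frac w2$ is asymptotic to $Az^{1/2}$, together with four derivatives, for some $A>0$. Therefore
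$$g_\beta[w]=z^{-2}\big(\phi_1(z)(dz^2+d\theta^2)+\phi_2(z)\,dy^2\big),$$
where $\phi_i\to A^{-4}$ and $(z\partial_z)^j\phi_i\to0$ for $1\leq j\leq4$. This says that $g_\beta[w]-A^{-4}g_H$ tends to zero in $C^4$, measured with respect to $g_H$. Interpolate linearly between $g_\beta[w]$ and $A^{-4}g_H$ on $\{z_1\leq z\leq2z_1\}$, using a fixed cutoff function of $z/z_1$. Since $g_H$ is homogeneous and admissible, the result is admissible for small $z_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:collar}]
Choose $z_0\in(0,\frac14)$ such that $g_*$ is a multiple of $g_H$ for $1-t\leq2z_0$, and take $\lambda>\max\{4\beta,2\pi/z_0\}$. The map
$$\Psi(t,\theta,y)=(t/\lambda,\ \theta/\lambda,\ c^{-1}\lambda^{\beta-1}y)$$
satisfies $c^2\lambda^{2-2\beta}\Psi^*g_\beta=g_\psi$ for $t\geq2\beta$. Put $T=\lambda(1-z_0)$. Define $\hat g=g_\psi$ for $t\leq\lambda/2$, and $\hat g=c^2\lambda^{2-2\beta}\Psi^*g_*$ for $2\beta\leq t\leq T$. The two definitions agree on the overlap. Property (3) holds with $\kappa=\lambda^\beta/c$, because $\lambda-T=\lambda z_0>2\pi$.
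\end{proof}

\subsection{Gluing at the two ends}
For $\alpha\in[0,2\pi]$ and $L>0$, let $\T_{\alpha,L}$ be the quotient of the $(\theta,y)$-plane by the lattice spanned by $(2\pi,0)$ and $(\alpha,L)$. The metrics $g_F$ and $\hat g$ descend to these quotients. At the flat end, the collar can be attached to any admissible metric close to $g_F$.

\begin{lemma}\label{lem:glue}
There is $\eps_0>0$, independent of $\alpha$ and $L$, with the following property. If $\gamma$ is an admissible metric on $[-1,2]\times\T_{\alpha,L}$ and $|\gamma-g_F|_4\leq\eps_0$ everywhere, then there is an admissible metric on $[-1,T]\times\T_{\alpha,L}$ which equals $\gamma$ for $t\leq0$ and $\hat g$ for $t\geq2$.
\end{lemma}

\begin{proof}
Fix a smooth function $\zeta(t)$ equal to $1$ for $t\leq1$ and to $0$ for $t\geq2$, and consider $\hat g+\zeta(\gamma-g_F)$. For $1\leq t\leq2$ it is admissible when $\eps_0$ is small, by continuity. For $0<t\leq1$ it equals $\gamma+h$. The $Q$-curvature is a smooth function of the $4$-jet of the metric, so the mixed second difference satisfies, pointwise,
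$$\big|Q_{\gamma+h}-Q_\gamma-Q_{g_F+h}+Q_{g_F}\big|\leq C|\gamma-g_F|_4\,|h|_4 .$$
Since $Q_{g_F}=0$, Proposition \ref{prop:collar}(2) gives $Q_{\gamma+h}\geq Q_\gamma+(1-C'\eps_0)Q_{\hat g}>0$. The same argument with $2$-jets gives $\sigma_{\gamma+h}<0$.
\end{proof}

At the other end we attach a knot exterior. We use three facts about the boundary torus of the maximal cusp of a hyperbolic knot in $\Sph^3$.
\begin{itemize}
\item The meridian has length at least $1$ (Thurston; see \cite[Section 1.4]{LP16}).
\item The meridian has length at most $6$ (\cite{Ago00,Lac00}).
\item If the knot has a prime, twist reduced alternating diagram with $\mathrm{tw}$ twist regions, then the torus has area at least $A_0(\mathrm{tw}-2)$, where $A_0>0$ is universal (\cite[Theorem 1.1]{LP16}).
\end{itemize}
By \cite{Men84}, there are hyperbolic alternating knots $\mathcal K_j$ with $\mathrm{tw}\to\infty$. Let $N_j$ be the compact exterior of $\mathcal K_j$.

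\begin{proposition}\label{prop:plug}
There are $\alpha_j\in[0,2\pi]$ and $L_j\to\infty$ such that, with $\T_j=\T_{\alpha_j,L_j}$, the metric $\hat g$ on $(0,T]\times\T_j$ extends to an admissible metric on $((0,T]\times\T_j)\cup N_j$. Here $\partial N_j$ is identified with $\{T\}\times\T_j$ so that the meridian of $\mathcal K_j$ is the $\theta$-circle.
\end{proposition}

\begin{proof}
Write the maximal cusp of $\Sph^3\setminus\mathcal K_j$ as the quotient of $\{z>z_j\}$, with the metric $z^{-2}(dz^2+d\theta^2+\kappa^2dy^2)$, by a lattice of translations. Normalize so that the meridian is $(2\pi,0)$, and choose a second generator $(\alpha_j,L_j)$ with $\alpha_j\in[0,2\pi]$ and $L_j>0$. The bounds on the meridian give $\pi/3\leq z_j\leq2\pi$. The area $2\pi\kappa L_j/z_j^2$ tends to infinity, so $L_j\to\infty$.

Since $\lambda-T>2\pi$, the torus $\{z=\lambda-T\}$ lies inside the cusp. Remove $\{z>\lambda-T\}$ and multiply the hyperbolic metric by $b^2$. By Proposition \ref{prop:collar}(3), the result joins smoothly to $\hat g$ under $z=\lambda-t$.
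\end{proof}

\section{Compactly supported deformations of Euclidean space}\label{sec:island}

\subsection{Dimension three}
Let $X=\R^3\#(\Sph^1\times\Sph^2)$, with the connected sum formed inside $B_{1/4}$. For $r\geq\frac12$, let $X_r$ be the compact region of $X$ bounded by the sphere $\{|x|=r\}$. Let $\Sigma\subset\Int X_{1/2}$ be a sphere $\{\mathrm{pt}\}\times\Sph^2$.

We begin with a background metric. Put $\chi(x)=\chi_\Lambda(x/5)$. By Lemma \ref{lem:bump}, for large $\Lambda$ the metric $g_E[\chi]$ is admissible on $\{\frac12\leq|x|<5\}$. Extend it arbitrarily over $X_{1/2}$ to a metric $g'$.

We recall Lohkamp's theorem \cite[Theorem 1]{Loh99}. Let $U$ be an open set, and let $\rho$ be a smooth function with $\rho<R_{g'}$ on $U$ and $\rho=R_{g'}$ elsewhere. Then, for each $\eps>0$, the metric can be changed inside the $\eps$-neighborhood of $U$ so that its scalar curvature there lies between $\rho-\eps$ and $\rho$. We apply this with $U=\Int X_{3/4}$ and with $\rho<0$ on $X_1$. We obtain a metric $g$ on $X$ such that
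\begin{equation}\label{eq:background}
R_g<0\ \text{ on }\Int X_5,\qquad Q_g>0\ \text{ on }\{1\leq|x|<5\},\qquad g=g_E\ \text{ on }\{|x|\geq5\}.
\end{equation}

The next lemma moves the remaining negative $Q$-curvature to finitely many points. It depends on the embedding $W^{2,2}\subset C^{0,1/2}$, which is particular to this dimension.

\begin{lemma}\label{lem:points}
For every $\eps>0$ there are a finite set $\Pi\subset X_2\setminus\Sigma$ and a continuous function $w$, supported in $X_4$ and smooth away from $\Pi$, such that
\begin{enumerate}
\item $g[w]$ is admissible on $\Int X_5\setminus\Pi$;
\item for all small $\rho>0$, we have $\sum_{k=0}^4\rho^k|\nabla^kw|\leq\eps$ at every point whose distance from $\Pi$ is at least $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a smooth function $F\geq0$, supported in $\Int X_2$, with $Q_g+F>0$ on $X_4$. By G{\aa}rding's inequality, $P_g+c_0$ is coercive on $W^{2,2}_0(X_5)$ for some constant $c_0$. Choose nonnegative measures $\mu_i$, supported on finite sets $\Pi_i\subset X_2\setminus\Sigma$, which converge weakly to $F\,dv_g$. The embedding $W^{2,2}_0\subset C^0$ is compact, so they converge in the norm of the dual of $W^{2,2}_0$. Hence the solutions $v_i\in W^{2,2}_0(X_5)$ of
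\begin{equation}\label{eq:sources}
(P_g+c_0)v_i=F-\mu_i
\end{equation}
tend to zero in $W^{2,2}$, and therefore uniformly. They are smooth away from $\Pi_i$. By interior estimates, they tend to zero in $C^4$ on $\{3\leq|x|\leq4\}$. For large $i$,
$$Q_g+P_gv_i=Q_g+F-c_0v_i>0\qquad\text{on }X_3\setminus\Pi_i .$$

For the scalar curvature, write $P_g=\Delta_g^2+\mathcal B$ with $\mathcal B$ of second order. Equation \eqref{eq:sources} becomes
$$\Delta_g(-\Delta_gv_i)=\mu_i+f_i,\qquad f_i=(\mathcal B+c_0)v_i-F .$$
The functions $f_i$ are bounded in $L^2$. So the solutions of $\Delta_gy_i=f_i$ that vanish on $\partial X_5$ are bounded in $W^{2,2}\subset C^{0,1/2}$. For $p\in X_3\setminus\Pi_i$, the function $-\Delta_gv_i-y_i+y_i(p)$ is subharmonic in the sense of distributions. The mean value inequality on a small ball of radius $r$ about $p$ gives
$$-\Delta_gv_i(p)\leq C\big(r^{-3/2}\|\Delta_gv_i\|_{L^2}+r^{1/2}\big),$$
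with $C$ independent of $i$, $p$ and $r$. Letting $i\to\infty$ and then $r\to0$, we find
$$\liminf_{i\to\infty}\ \inf_{X_3\setminus\Pi_i}\Delta_gv_i\geq0 .$$
Since $\sigma_g<0$ on $X_3$, it follows that $-\sigma_g+D_gv_i>0$ on $X_3\setminus\Pi_i$ for large $i$.

Fix a cutoff function $\zeta$ equal to $1$ on $X_3$ and supported in $X_4$. Put $w=\zeta v_i$ and $\Pi=\Pi_i$. For large $i$, property (1) follows from the above, \eqref{eq:background} and \eqref{eq:conf}. Finally, Schauder estimates for \eqref{eq:sources} on balls of radius $\rho/2$ give
$$\sum_{k=0}^4\rho^k|\nabla^kw|\leq C\big(\|v_i\|_{C^0}+\rho^4\big)$$
at distance at least $\rho$ from $\Pi_i$. The constant is independent of $i$ and of small $\rho$, so (2) holds for large $i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:island} for $n=3$]
Take $w$ and $\Pi$ from Lemma \ref{lem:points}, where $\eps$ is a small constant depending only on $\eps_0$. Since $\Int X_3\setminus\Sigma$ is connected, there is a smooth embedded closed curve $\mathcal C\subset\Int X_3$ which contains $\Pi$ and meets $\Sigma$ transversally in exactly one point. Parametrize it by $g$-arclength as $c(s)$, let $\ell$ be its length, and choose a smooth periodic orthonormal normal frame $\mathbf n_1,\mathbf n_2$. This is possible because $X$ is orientable.

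\emph{Step 1: replacing a tube.} Put $\rho_j=\ell/L_j$, so that $\rho_j\to0$. Using the exponential map of $g$, define
$$\Phi_j(t,\theta,y)=\exp_{c(\rho_jy)}\big(\rho_je^{-t}(\cos\theta'\,\mathbf n_1+\sin\theta'\,\mathbf n_2)\big),\qquad\theta'=\theta-\frac{\alpha_jy}{L_j}.$$
This map is invariant under the lattice of $\T_j$. For large $j$ it identifies $[-1,\infty)\times\T_j$ with a tubular neighborhood of $\mathcal C$, with $\mathcal C$ removed. Since $\rho_j\to0$ and $\alpha_j/L_j\to0$,
$$\sup_{-1\leq t\leq2}\big|\rho_j^{-2}\Phi_j^*g-g_F\big|_4\to0 .$$
The image of $\{-1\leq t\leq2\}$ has distance at least $e^{-2}\rho_j$ from $\Pi$. So Lemma \ref{lem:points}(2) gives $|w\circ\Phi_j|_4\leq C\eps$ there for large $j$, with an absolute constant $C$. Hence, by the choice of $\eps$, the admissible metric $\gamma=\rho_j^{-2}\Phi_j^*(g[w])$ satisfies $|\gamma-g_F|_4\leq\eps_0$ for some large $j$, which we now fix.

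Remove from $X$ the open tube of radius $\rho_j$ about $\mathcal C$, and glue in $([0,T]\times\T_j)\cup N_j$. Call the resulting manifold $Y$. Outside the tube we keep $g[w]$. On the new piece we use $\rho_j^2$ times the metric given by Lemma \ref{lem:glue} and Proposition \ref{prop:plug}. The singular set $\Pi$ has been removed, so this is a smooth metric on $Y$. It is Euclidean on $\{|x|\geq5\}$ and admissible everywhere else.

\emph{Step 2: identifying $Y$.} Adding the point at infinity turns $X$ into $\Sph^1\times\Sph^2$. A regular neighborhood of $\Sigma\cup\mathcal C$ is a copy of $\Sph^1\times\Sph^2$ with a ball removed. Since $\Sph^1\times\Sph^2$ is prime, the complement of this neighborhood is a ball. Thus the exterior of $\mathcal C$, cut along the disk that remains of $\Sigma$, is a ball. In other words, this exterior is a solid torus whose meridian disk is bounded by a $\theta$-circle.

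The $\theta$-circle is also the meridian of $\mathcal K_j$. Therefore $Y\cup\{\infty\}$ is the meridional Dehn filling of $N_j$, which is $\Sph^3$. By the disk theorem \cite{Pal60}, there is a diffeomorphism $Y\to\R^3$ equal to the identity on $\{|x|\geq5\}$. Pushing the metric forward and rescaling proves the theorem.
\end{proof}

\subsection{Higher dimensions}

\begin{proof}[Proof of Theorem \ref{thm:island} for $n\geq5$]
Let $N$ be a closed orientable hyperbolic three-manifold. The product $N\times\R^{n-3}$ has
$$\sigma=-\frac3{n-1},\qquad Q=\frac{3(n-4)^2(3n-4)}{2(n-1)^2(n-2)^2}.$$
On functions of $y\in\R^{n-3}$, its operators are
$$P=\Delta^2+\frac{3(n-2)^2+12}{(n-1)(n-2)}\,\Delta+mQ,\qquad D=\Delta+\frac{3m}{n-1}.$$
All the coefficients are positive, because $m>0$. By Lemma \ref{lem:bump}, there is $\Lambda_1$ such that $\Delta\chi_{\Lambda_1}$ and $\Delta^2\chi_{\Lambda_1}$ are positive on $\{\frac12\leq|y|<1\}$. Put $w_1(y)=\chi_{\Lambda_1}(y/L)$. On $\{|y|\leq L/2\}$ the terms of order zero dominate when $L$ is large. For such $L$ we have $\bP w_1>0$ on all of $N\times B_L$.

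By Hirsch's theorem \cite{Hir61}, $N$ embeds in $\R^5$. The normal bundle is an oriented plane bundle with zero Euler class, so it is trivial. Hence $N\times\overline B_L$ embeds in $B_{1/2}\subset\R^n$, and we may assume that the interior of the image contains a closed ball $\overline B_a$. Extend the product metric to a metric $g$ on $\R^n$ which is Euclidean outside $B_{1/2}$, and extend $w_1$ by zero. Then $\bP_gw_1\geq0$ everywhere, with strict inequality on $\overline B_a$.

By Lemma \ref{lem:bump}, we can choose $\Lambda$ and then a large $s_1$ such that $\bQ_g+s_1\bP_g\chi_\Lambda>0$ on $\{a\leq|x|<1\}$. For large $s_2$, the function $w=s_1\chi_\Lambda+s_2w_1$ satisfies $\bQ_g+\bP_gw>0$ on all of $B_1$. Since $1+mw\geq1$, the metric $g[w]$ is defined, and it has the required properties.
\end{proof}

\section{Increasing the $Q$-curvature}\label{sec:increase}

We now insert many small copies of the metric of Theorem \ref{thm:island} into a given manifold.

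\begin{lemma}\label{lem:insert}
There are constants $\eps_1,c_1,C_1>0$, depending only on $n$, with the following property. Let $\gamma$ be a metric on $\overline B_1$ with $\|\gamma-g_E\|_{C^4}\leq\eps_1$ which is admissible on $\{\frac12\leq|x|\leq1\}$. Then there is a metric $\gamma^\sharp$, equal to $\gamma$ to infinite order along $\partial B_1$, such that $C_1^{-1}g_E\leq\gamma^\sharp\leq C_1g_E$ and
$$\bQ_{\gamma^\sharp}\geq c_1\ \text{ on }\overline B_{1/2},\qquad\bQ_{\gamma^\sharp}\geq\tfrac12\bQ_\gamma\ \text{ on }\overline B_1\setminus B_{1/2}.$$
\end{lemma}

\begin{proof}
Let $g_I$ be the metric of Theorem \ref{thm:island}, rescaled so that it is admissible on $B_{1/2}$ and Euclidean elsewhere. Choose $\Lambda$ such that $\bP\chi_\Lambda>0$ on $\{\frac14\leq|x|<1\}$, both for $g_I$ and for all metrics in a fixed $C^4$-neighborhood of $g_E$. For small $\tau>0$, the metric $g_I[\tau\chi_\Lambda]$ is admissible on $\overline B_{1/2}$. Indeed, this holds on $\overline B_{1/4}$ by continuity, and on the rest by \eqref{eq:conf}. Fix such a $\tau$, small enough for \eqref{eq:half} to apply, and put
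$$\gamma^\sharp=(\gamma+g_I-g_E)[\tau\chi_\Lambda].$$
For small $\eps_1$, the estimate on $\overline B_{1/2}$ follows by continuity. Outside $B_{1/2}$ we have $\gamma^\sharp=\gamma[\tau\chi_\Lambda]$, and \eqref{eq:half} gives the other estimate.
\end{proof}

\begin{proposition}\label{prop:increase}
On a closed manifold $(M^n,\bar g)$ there are smooth metrics $g_i$ which satisfy (2) and (3) of Theorem \ref{thm:approx}, with $\min_MQ_{g_i}\to\infty$ and $\max_MR_{g_i}\to-\infty$.
\end{proposition}

\begin{proof}
Fix $a\in(0,\frac1{16})$. For small $r>0$, choose a maximal $\frac r2$-separated set $\{p_j\}$ in $(M,\bar g)$. The balls $B(p_j,\frac r2)$ cover $M$, the balls $B(p_j,\frac r4)$ are disjoint, and the balls $B(p_j,r)$ overlap with multiplicity bounded in terms of $n$. Using normal coordinates at each $p_j$, define
$$w=r\sum_j\chi_\Lambda\big(r^{-1}\exp_{p_j}^{-1}(\cdot)\big).$$
In the rescaled coordinates, $r^{-2}\bar g$ converges smoothly to $g_E$ as $r\to0$. So Lemma \ref{lem:bump} provides $\Lambda=\Lambda(a)$ for which
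$$P_{\bar g}w\geq e^{-4\Lambda/3}r^{-3},\qquad D_{\bar g}w\geq e^{-4\Lambda/3}r^{-1}\qquad\text{outside }\bigcup_jB(p_j,ar).$$
Moreover $r^k|\nabla^kw|\leq C(a)\,r$ for $0\leq k\leq4$. Hence $\bar g[w]\to\bar g$ uniformly as $r\to0$, and both components of $\bQ_{\bar g[w]}$ tend uniformly to $+\infty$ outside the balls $B(p_j,ar)$.

Let $U_j=B(p_j,2ar)$. These balls have mutual distances at least $r/4$. In normal coordinates rescaled so that $U_j$ is the unit ball, $(2ar)^{-2}\bar g[w]$ tends to $g_E$ in $C^4$, uniformly in $j$. For small $r$ we can therefore apply Lemma \ref{lem:insert} in every $U_j$. After scaling back, we obtain a smooth metric $g_{a,r}$ on $M$ with the following properties.
\begin{itemize}
\item Both components of $\bQ_{g_{a,r}}$ tend uniformly to $+\infty$ on $M$ as $r\to0$.
\item $C^{-1}\bar g\leq g_{a,r}\leq C\bar g$, with $C=C(n)$.
\item $g_{a,r}=(1+o(1))\bar g$ outside $\bigcup_jU_j$, and this union has $\bar g$-volume at most $C(n)a^n\Vol_M(\bar g)$.
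\end{itemize}

It remains to compare distances. Let $\gamma,\gamma'$ be the metrics $\bar g,g_{a,r}$, in either order, and take a $\gamma$-minimizing path from $p$ to $p'$. Find the first ball $\overline U_j$ that the path meets. Replace the portion between its first and last points in this ball by a path of $\gamma'$-length at most $C(n)ar$. Repeat this along the remainder. Between two consecutive replacements, the path has $\gamma$-length at least $r/5$. So there are at most $1+5\dist_\gamma(p,p')/r$ replacements, and
$$\dist_{\gamma'}(p,p')\leq\big(1+o(1)+5C(n)a\big)\dist_\gamma(p,p')+C(n)ar .$$
Now take $g_i=g_{a_i,r_i}$, where $a_i\to0$ and $r_i$ is sufficiently small for each $a_i$.
\end{proof}

\section{Prescribing $Q$-curvature and volume}\label{sec:prescribe}

The last ingredient turns an inequality into an equation.

\begin{proposition}\label{prop:lower}
Let $(M^n,g)$ be closed, and let $f\in C^\infty(M)$ satisfy $f<Q_g$. There are smooth metrics $g_k$ with $Q_{g_k}=f$ and $\Vol_M(g_k)=\Vol_M(g)$, such that $g_k\to g$ in $C^1$ and $R_{g_k}\to R_g$ uniformly.
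\end{proposition}

Fix $p>n$ with conjugate exponent $p'$, and let $W^{-2,p}$ be the dual of $W^{2,p'}$. All norms are taken with respect to $g$. We first lower the $Q$-curvature by a given amount $F$ in a weak sense.

\begin{lemma}\label{lem:osc}
Let $F$ range over a set of smooth positive functions which is bounded in $C^2$ and bounded away from zero. For large $\lambda$ there are smooth metrics $\gamma=\gamma_{\lambda,F}$, depending continuously on $F$, such that
$$\|\gamma\|_{C^2}\leq C,\qquad\|\gamma-g\|_{C^1}+\|\sigma_\gamma-\sigma_g\|_{C^0}\leq C\lambda^{-1},$$
and
\begin{equation}\label{eq:weak}
\left|\int_M\phi\,P_\gamma u\,dv_\gamma-\int_M\phi\,(P_g-mF)u\,dv_g\right|\leq C\lambda^{-1}\|u\|_{W^{2,p}}\|\phi\|_{W^{2,p'}}
\end{equation}
for all smooth $u$ and $\phi$. The constant $C$ is independent of $\lambda$ and $F$.
\end{lemma}

\begin{proof}
Choose finitely many smooth functions $\zeta_j$, supported in coordinate balls, with $\sum_j\zeta_j^2=1$. On the $j$-th ball let $\varphi_j$ be a nonzero multiple of a coordinate function. Choose the multiples successively so large that $|d\varphi_j|>|d\varphi_i|$ on the intersection of the supports whenever $j>i$. Since $n\geq3$, on each ball there is a smooth symmetric $2$-tensor $U_j$ with
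$$|U_j|=1,\qquad tr_gU_j=0,\qquad U_j(\nabla\varphi_j,\cdot)=0 .$$
Define $\gamma=g+h$, where
$$h=2(n-2)\lambda^{-2}\sqrt F\,\sum_j\zeta_j|d\varphi_j|^{-2}\cos(\lambda\varphi_j)\,U_j .$$
The conditions on $U_j$ make the trace and divergence terms in the linearized Ricci tensor $O(\lambda^{-1})$. So $Ric_\gamma=Ric_g-\frac12\Delta_gh+O(\lambda^{-1})$, and therefore, uniformly on $M$,
$$\sigma_\gamma=\sigma_g+O(\lambda^{-1}),\qquad S_\gamma=S_g+\sqrt F\,\sum_j\zeta_j\cos(\lambda\varphi_j)\,U_j+O(\lambda^{-1}).$$
It follows that $S_\gamma-S_g$ and $2|S_\gamma|^2-2|S_g|^2-F$ are, up to $O(\lambda^{-1})$, finite sums of terms $A\cos(\lambda\varphi)$. Here $\varphi$ is one of $\varphi_j$, $2\varphi_j$ and $\varphi_i\pm\varphi_j$ with $i\neq j$. The coefficient $A$ is bounded in $C^1$ and is supported in a fixed compact set on which $d\varphi\neq0$. One integration by parts gives
\begin{equation}\label{eq:RL}
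\left|\int_M\cos(\lambda\varphi)\,\langle A,Z\rangle\,dv_g\right|\leq C\lambda^{-1}\|Z\|_{W^{1,1}}
\end{equation}
for every function or tensor $Z$ of the appropriate type.

By \eqref{eq:Q} and the definition of the Paneitz operator, $\int_M\phi P_\gamma u\,dv_\gamma$ is the integral of
$$\Delta u\,\Delta\phi-4S(\nabla u,\nabla\phi)+(n-2)\sigma\langle\nabla u,\nabla\phi\rangle-m\sigma\Delta(u\phi)+m\Big(\frac n2\sigma^2-2|S|^2\Big)u\phi,$$
with all quantities computed for $\gamma$. Replacing the metric, the connection, the volume form and $\sigma$ by those of $g$ produces an error bounded by the right side of \eqref{eq:weak}. The two terms involving $S$ are then handled by \eqref{eq:RL}, with $Z=\nabla u\otimes\nabla\phi$ and $Z=u\phi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
The operator $\mathscr L=P_g-mQ_g-4f$ is elliptic and formally self-adjoint. Let $\mathcal N$ be its kernel, a finite dimensional space of smooth functions. The map
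$$(w,\xi)\mapsto\mathscr Lw+\xi,\qquad(W^{2,p}\cap\mathcal N^\perp)\times\mathcal N\to W^{-2,p},$$
is an isomorphism. Let $G_1$ and $G_2$ be the two components of its inverse.

Let $\eps>0$ be small and put $\lambda=\eps^{-2}$. For $\xi\in\mathcal N$ and $s\in\R$ with $\|\xi\|_{L^2}\leq\eps$ and $|s-1|\leq\eps$, set
$$F=Q_g-sf-\xi>0,\qquad\gamma=\gamma_{\lambda,F}.$$
We will find $w$, $\xi$ and $s$ such that
\begin{equation}\label{eq:goal}
Q_{\gamma[w]}=sf,\qquad s^{n/4}\Vol_M(\gamma[w])=\Vol_M(g).
\end{equation}

With $u=1+mw$, the first equation is $m^{-1}P_\gamma u=sfu^q$. Test it against $\phi\,dv_\gamma$ and use \eqref{eq:weak}. It takes the form
$$m^{-1}(P_g-mF)u-sfu^q+\mathcal E(w)=0\qquad\text{in }W^{-2,p},$$
where the size and the Lipschitz constant of $\mathcal E$ on the ball $\{\|w\|_{W^{2,p}}\leq\eps\}$ are at most $C\eps^2$. Since $m(q-1)=4$, this equation is equivalent to $\mathscr Lw+\xi=\mathcal R(w,\xi,s)$, where
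$$\mathcal R=4(s-1)fw-m\xi w+sf\big[(1+mw)^q-1-mqw\big]-\mathcal E(w).$$
Recall that $W^{2,p}\subset C^1$. On the same ball, $\|\mathcal R\|_{W^{-2,p}}\leq C\eps^2$, and $\mathcal R$ is Lipschitz in $w$ with constant $C\eps$. So for each $(\xi,s)$, the contraction principle gives a unique solution $w=w(\xi,s)$ of $w=G_1\mathcal R(w,\xi,s)$ in this ball. It depends continuously on $(\xi,s)$ and satisfies $\|w\|_{W^{2,p}}\leq C\eps^2$.

Now consider the continuous map
$$(\xi,s)\mapsto\Big(G_2\mathcal R(w(\xi,s),\xi,s),\ \big(\Vol_M(g)/\Vol_M(\gamma[w(\xi,s)])\big)^{4/n}\Big).$$
Its image lies within $C\eps^2$ of $(0,1)$. For small $\eps$ it therefore maps the compact convex set $\{\|\xi\|_{L^2}\leq\eps,\ |s-1|\leq\eps\}$ into itself, and it has a fixed point by Brouwer's theorem. At this point \eqref{eq:goal} holds weakly. The metric $\gamma$ is smooth and $u$ is positive, so $w$ is smooth by elliptic regularity. The metric $g_\eps=s^{1/2}\gamma[w]$ has $Q$-curvature $f$ and the same volume as $g$, and $g_\eps\to g$ in $C^1$ as $\eps\to0$.

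Finally, the metrics $g_\eps$ are bounded in $W^{2,p}$, so their Schouten tensors are bounded in $L^p$. By \eqref{eq:conf} and Lemma \ref{lem:osc}, $\sigma_{g_\eps}\to\sigma_g$ in $L^p$. By \eqref{eq:Q}, the functions
$$\Delta_{g_\eps}\sigma_{g_\eps}=-f-2|S_{g_\eps}|^2+\frac n2\sigma_{g_\eps}^2$$
are bounded in $L^{p/2}$. Since the metrics converge in $C^1$, the $L^{p/2}$ estimates bound $\sigma_{g_\eps}$ in $W^{2,p/2}$. This space embeds compactly in $C^0$, so $\sigma_{g_\eps}\to\sigma_g$ uniformly.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:approx}]
Take the metrics of Proposition \ref{prop:increase}. Their volumes converge to $\Vol_M(\bar g)$. After multiplying them by constants that tend to $1$, we may assume that the volumes all equal $\Vol_M(\bar g)$. Discard finitely many terms so that their $Q$-curvatures exceed $f$. By Proposition \ref{prop:lower}, the $i$-th metric can be replaced by one with $Q$-curvature $f$ and the same volume, whose ratio to it lies between $1-2^{-i}$ and $1+2^{-i}$, and whose scalar curvature differs from the previous one by at most $1$. These metrics satisfy (1), (2) and (3).
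\end{proof}

\begin{proof}[Proofs of Theorem \ref{thm:three} and Corollary \ref{cor:conj}]
Apply Theorem \ref{thm:approx} to any metric of the desired volume, and take $i$ large. For the corollary, $f$ is the $Q$-curvature of the hyperbolic metric. The case $n=4$ of Conjecture \ref{conj} is proved in \cite[Section 6]{LY21}.
\end{proof}

\section{Remarks and further discussions}\label{sec:remarks}

\begin{remark}
Dimension four is a true exception in each of our theorems. A metric on $\R^4$ as in Theorem \ref{thm:island} could be transplanted to a flat torus. This would give a metric on $T^4$ with positive total $Q$-curvature, whereas the Gauss--Bonnet--Chern formula gives $\int_{T^4}Q_g\,dv_g=-\frac14\int_{T^4}|W_g|^2dv_g$.
\end{remark}

\begin{remark}
The sign of the scalar curvature in Theorem \ref{thm:three} cannot be reversed. If a closed three-manifold has $R_g>0$ and $Q_g>0$, then $\int_M(\sigma_g^2-|S_g|^2)\,dv_g>0$ by \eqref{eq:Q}. By \cite{CD10,GLW10}, it then carries a conformal metric of positive Ricci curvature, so its fundamental group is finite. Likewise, Theorem \ref{thm:island} shows that the rigidity statement in the fourth order positive energy theorem of \cite{ALL21} is false without a hypothesis on the scalar curvature or the Yamabe invariant.
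\end{remark}

The two signs are in fact separated inside the space of metrics with positive $Q$-curvature.

\begin{corollary}
Let $n\geq3$ and $n\neq4$. The space of metrics on $\Sph^n$ with $Q_g>0$ is disconnected in the $C^\infty$ topology, and the volume is unbounded on the set of metrics whose $Q$-curvature equals that of the unit sphere.
\end{corollary}

\begin{proof}
At a minimum point of $\sigma_g$, formula \eqref{eq:Q} gives $Q_g\leq\frac n2\sigma_g^2$, as in \cite{JLW26}. So the continuous function $g\mapsto\min R_g$ has no zero on this space. It is positive at the round metric and negative at the metrics given by Theorem \ref{thm:approx}. The second assertion is part of that theorem.
\end{proof}

\begin{remark}
The convergence in Theorem \ref{thm:approx} cannot be improved to $C^4$, by the local theorems of \cite{LY16,LY21}. Our metrics are far from $\bar g$ in that topology. Thus our results do not decide the local form of Conjecture \ref{conj}, for metrics $C^4$-close to the hyperbolic one, which is also raised in \cite{LY21}.
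\end{remark}

\end{document}
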